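# Noether–Lefschetz divisors do not generate the effective cone of the moduli space of K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Peterson asked whether the effective cone of the moduli space $\mathcal F_{2d}$ of quasi-polarized K3 surfaces of degree $2d$ is generated by irreducible Noether–Lefschetz divisors. We show that the answer is no for every $d\notin\{1,2,4\}$. We also show that, among orthogonal modular varieties of dimension at least three whose lattice splits two hyperbolic planes, the two cones agree in only finitely many cases.

## 1. Introduction

Let $\Lambda$ be an even lattice of signature $(n,2)$ with $n\ge3$, and let $\mathcal D$ be its type IV domain. Let $\Gamma_\Lambda\subset O^+(\Lambda)$ be the subgroup acting trivially on $\Lambda^\vee/\Lambda$. For $\Gamma\subset O^+(\Lambda)$ of finite index put $X_\Gamma=\Gamma\backslash\mathcal D$. The images of the rational hyperplanes $v^\perp\subset\mathcal D$ are the irreducible Noether–Lefschetz (NL) divisors. They generate a subcone of the effective cone,
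$$\mathrm{Eff}^{NL}(X_\Gamma)\subset \mathrm{Eff}(X_\Gamma)\subset\mathrm{Pic}_{\mathbb Q}(X_\Gamma).$$
For $\Lambda=2U\oplus2E_8\oplus\langle2d\rangle$ and $\Gamma=\Gamma_\Lambda$ we get $X_\Gamma=\mathcal F_{2d}$. Peterson asked whether the two cones of $\mathcal F_{2d}$ are equal [Pe, Question 3.19].

### Previous results

- NL divisors span $\mathrm{Pic}_{\mathbb Q}(\mathcal F_{2d})$, by Bergeron–Li–Millson–Moeglin [BLMM].
- The NL cone is rational polyhedral, by Bruinier–Möller [BM]. Barros–Beri–Flapan–Williams [BBFW] showed how to compute its generators.
- Barros–Flapan–Zuffetti [BFZ] proved that many NL divisors are extremal in the pseudo-effective cone. They also proved equality of the cones for the fourfold attached to $2U\oplus\langle2\rangle\oplus\langle6\rangle$. They record that the question was not decided for any $\mathcal F_{2d}$.
- Barros–He–Kiefer [BHK] obtained bounds for the effective cone of the moduli space of cubic fourfolds.

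To my knowledge, no orthogonal modular variety of dimension at least three was known for which the cones differ.

### New results

Call a nonzero holomorphic modular form of positive weight *special* if its divisor is supported on rational hyperplanes. The *unigonal divisor* of $\mathcal F_{2d}$ parametrizes K3 surfaces with an isotropic class of degree one. Let $\mathcal H_u$ be its reduced preimage in $\mathcal D$.

**Theorem 1.** *Let $d\ge3$ and $d\ne4$.*

1. *For every rational $t>0$ with $1+t\le1.536\,d^{10/19}$, there is a nonzero modular form on $\mathcal F_{2d}$, of some weight $k>0$, vanishing to order at least $tk$ along $\mathcal H_u$.*
2. *If a special form of weight $k$ vanishes to order $a_u$ along $\mathcal H_u$, then*
$$1+a_u/k\le\min\{1.5352\,d^{10/19},\ 1.763\,d^{1/2}\}.$$

*Consequently $\mathrm{Eff}^{NL}(\mathcal F_{2d})\ne\mathrm{Eff}(\mathcal F_{2d})$.*

So these moduli spaces contain prime divisors that are not $\mathbb Q$-linearly equivalent to any effective combination of NL divisors. Since the NL cone is rational polyhedral, its closure is also strictly smaller than the pseudo-effective cone. The ratio between the bounds in (1) and (2) tends to infinity with $d$.

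**Theorem 2.**

1. *Fix $n\ge3$. For all but finitely many even lattices $\Lambda=2U\oplus\Lambda_0$ of signature $(n,2)$, we have $\mathrm{Eff}^{NL}(X_\Gamma)\neq\mathrm{Eff}(X_\Gamma)$ for every $\Gamma\subset O^+(\Lambda)$ of finite index.*
2. *There is an $n_0$ such that the cones differ for every even lattice $\Lambda$ of signature $(n,2)$ with $n\ge n_0$ and every $\Gamma\subset\Gamma_\Lambda$ of finite index.*

*In particular, over all $n\ge 3$ together, the cones of $X_{\Gamma_\Lambda}$ agree for only finitely many lattices $\Lambda=2U\oplus\Lambda_0$.*

The K3 cases $d=1,2,4$ are not decided here; see §8.

### Method

Nikulin [Ni] showed that certain divisors are not zero sets of automorphic forms by restricting to a subdomain. The restriction must have zeros, so the divisor must meet the subdomain.

We use a quantitative form of this idea. A form of weight $k$ and order $a_u$ along $\mathcal H_u$ has a quasi-pullback [BKPS] of weight $k+a_u$ to a unigonal hyperplane. Its other zeros must therefore cut out a divisor of degree proportional to $k+a_u$ there. NL divisors meet $\mathcal H_u$ too little for this, unless $a_u/k=O(d^{1/2})$. On the other hand, a dimension count in the style of Gritsenko–Hulek–Sankaran [GHS] produces forms with $a_u/k$ of size $d^{10/19}$.

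This proves Theorem 1 for $d\ge189$. For smaller $d$ we correct the restriction identity by explicit cusp forms. Restriction to NL divisors and Poincaré series were used for other questions about these cones in [BFZ], [BHK] and [BBFW].

## 2. Notation and quoted results

Unless stated otherwise, $\Lambda=2U\oplus\Lambda_0$. Put $Q(v)=(v,v)/2$, $A=\Lambda^\vee/\Lambda$ and $\kappa=1+n/2$. Write $A[c]$ for the $c$-torsion of $A$, so that $|A[c]|\le c^{n-2}$. Let
$$I=\{(m,\gamma):\gamma\in A,\ m>0,\ m\equiv Q(\gamma)\bmod 1\}.$$
The *type* of $v\in\Lambda^\vee$ is $(Q(v),v+\Lambda)$. Let $Z(m,\gamma)$ be the sum of the hyperplanes $v^\perp$ over all $v$ of type $(m,\gamma)$. By Eichler's criterion, the primitive vectors of $\Lambda^\vee$ of a given type in $I$ form one $\Gamma_\Lambda$-orbit.

For a function $g$ on $I$, extended by zero, put
$$g^*(m,\gamma)=\sum_{l\ge1}\mu(l)\sum_{l\gamma'=\gamma}g(m/l^2,\gamma').$$
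Equivalently, $g(m,\gamma)=\sum_l\sum_{l\gamma'=\gamma}g^*(m/l^2,\gamma')$.

Let $F$ be a special form of weight $k$ for $\Gamma_\Lambda$. Let $a(m,\gamma)\ge0$ be its order along $v^\perp$, where $v$ is primitive of type $(m,\gamma)$. This function has finite support and is even in $\gamma$. Put $\hat a(m,\gamma)=\sum_l\mu(l)\,a(l^2m,l\gamma)$. Then
$$a(m,\gamma)=\sum_l\hat a(l^2m,l\gamma),\qquad \operatorname{div}F=\tfrac12\sum_I\hat a(m,\gamma)Z(m,\gamma).$$

Let $M^0$ be the space of holomorphic modular forms $g$ of weight $\kappa$ for the Weil representation of $\Lambda$ whose constant term has the form $g_0\mathfrak e_0$. Write $g(m,\gamma)$ for the other Fourier coefficients. We use three known facts.

**(A) The Borcherds relations.** For every $g\in M^0$,
$$-2k\,g_0=\sum_I\hat a(m,\gamma)\,g(m,\gamma)=\sum_I a(m,\gamma)\,g^*(m,\gamma).\tag{1}$$
Indeed, by Bruinier's converse theorem [Br, Theorem 5.12], $F$ is a constant multiple of a Borcherds product [Bo]. Its input has weight $2-\kappa$, polar coefficients $\hat a$, and constant coefficient $2k$ at $\mathfrak e_0$. The pairing of the input with $g$ is a weakly holomorphic form of weight 2 and level one, so its constant term vanishes. This gives the first equality. The second is a rearrangement.

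**(B) Poincaré and Eisenstein series** [Br, §1.2]. Put
$$b(m)=\frac{(2\pi)^\kappa m^{n/2}}{\Gamma(\kappa)\,|A|^{1/2}},\qquad j(x)=\frac{\Gamma(\kappa)\,J_{\kappa-1}(4\pi\sqrt x)}{(2\pi\sqrt x)^{\kappa-1}}=\sum_{i\ge0}\frac{(-4\pi^2x)^i}{i!\,(\kappa)_i},$$
$$s_c=c^{-\kappa}\varphi(c)\,|A[c]|^{1/2},\qquad S=\sum_{c\ge1}s_c .$$
We have $|j(x)|\le1$ for $x\ge 0$. For $(m_0,\gamma_0)\in I\cup\{(0,0)\}$ there is a form $P_{m_0,\gamma_0}\in M^0$ whose coefficients on $I$ are
$$P_{m_0,\gamma_0}(m,\gamma)=\tfrac12(\delta_{m_0,\gamma_0}+\delta_{m_0,-\gamma_0})(m,\gamma)-b(m)\sum_{c\ge1}W_c\,j(mm_0/c^2).\tag{2}$$
Here $\delta$ denotes an indicator function. The $W_c$ are real normalized Kloosterman sums, depending on both indices, with
$$W_1=\cos2\pi(\gamma,\gamma_0),\qquad |W_c|\le s_c.$$
The last inequality is the trivial bound. It holds because the Weil representation of a matrix with lower left entry $c$ has entries of absolute value at most $(|A[c]|/|A|)^{1/2}$ [St].

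The series is a cusp form if $m_0>0$. The Eisenstein series $P_{0,0}$ has constant term $\mathfrak e_0$, and we write its other coefficients as $-e(m,\gamma)$. Thus
$$|e(m,\gamma)-b(m)|\le(S-1)\,b(m),\qquad 2k=\sum_I a(m,\gamma)\,e^*(m,\gamma).\tag{3}$$

**(C) Volumes.** Measure volumes by powers of the Chern form of the Hodge bundle. For a neat subgroup $\Gamma'\subset\Gamma_\Lambda$ of finite index, the volume of $\Gamma'\backslash Z(m,\gamma)$ is $e(m,\gamma)$ times that of $X_{\Gamma'}$ [Ku]. By Hirzebruch–Mumford proportionality [Mu], the modular forms of weight $k$ on a neat quotient of dimension $r$ and volume $V$ form a space of dimension $Vk^r/r!+O(k^{r-1})$.

## 3. A criterion

Fix $(m,\gamma)\in I$. Let $\mathcal H$ be the reduced union of the $v^\perp$ with $v$ primitive of this type. Let $\Gamma\subset O^+(\Lambda)$ have finite index and preserve $\mathcal H$.

**Proposition 3.** *Let $t>0$ be rational with $S\,b(m)(1+t)^n\le1$.*

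1. *Some nonzero modular form for $\Gamma$, of weight $k>0$, vanishes to order at least $tk$ along $\mathcal H$.*
2. *Suppose every special form for $\Gamma_\Lambda$ satisfies $a(m,\gamma)<tk$, where $k$ is its weight. Then $\mathrm{Eff}^{NL}(X_\Gamma)\ne\mathrm{Eff}(X_\Gamma)$.*

*Proof.* (1) Choose a neat subgroup $\Gamma'\subset\Gamma\cap\Gamma_\Lambda$ of finite index, and let $V$ be the volume of $X_{\Gamma'}$. Let the hyperplanes $v_i^\perp$ represent the finitely many $\Gamma'$-orbits in $\mathcal H$. Let $V_i$ be the volume of the quotient of $v_i^\perp$ by its stabilizer. By (C) and (3), $\sum V_i\le S\,b(m)V$.

If a form $F$ of weight $k$ vanishes to order at least $h$ on $v_i^\perp$, then $F(Z)/(Z,v_i)^h$ restricts to a modular form of weight $k+h$ there. The restriction is holomorphic at the cusps, as the Fourier expansion of $F$ shows. It is zero exactly when the order exceeds $h$. So vanishing to order at least $tk$ along $\mathcal H$ imposes at most
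$$\sum_iV_i\sum_{0\le h<tk}\frac{(k+h)^{n-1}}{(n-1)!}+O(k^{n-1})\le S\,b(m)\big((1+t)^n-1\big)\frac{Vk^n}{n!}+O(k^{n-1})$$
linear conditions. For large $k$ this is less than the dimension of the space of forms, so a nonzero solution exists. The product of its translates over $\Gamma'\backslash\Gamma$ is the required form.

(2) Let $F$ be as in (1), and let $\pi:\mathcal D\to X_\Gamma$ be the projection. There is an effective $\mathbb Q$-divisor $D$ with $\pi^*D=\operatorname{div}F-tk\mathcal H$.

Suppose its class lies in the NL cone. Then $ND-\operatorname{div}f=D'$ for some $N>0$, some rational function $f$, and some effective combination $D'$ of NL divisors. The form $F^N/\pi^*f$ has weight $Nk$ and divisor $Ntk\mathcal H+\pi^*D'$. It is therefore holomorphic and special. The product of its translates over $(\Gamma\cap\Gamma_\Lambda)\backslash\Gamma_\Lambda$ contradicts the hypothesis. ∎

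## 4. Restriction to the unigonal divisor

In §§4–6 we take $\Lambda=2U\oplus2E_8\oplus\langle2d\rangle$ with $d\ge3$. Then $\kappa=21/2$, $A=\mathbb Z/2d$, $Q(r)=r^2/4d$, and
$$b(m)=\frac{B\,m^{19/2}}{\sqrt d},\qquad B=\frac{(4\pi)^{10}}{19!!}=149.981\ldots$$
Since $|A[c]|\le c$, we have $s_c\le\varphi(c)c^{-10}$ and $S\le\zeta(9)/\zeta(10)<1.001013$.

The unigonal hyperplanes have types $(1/4d,\pm1)$. We have $S\,b(1/4d)<1/(3490\,d^{10})$ and $1.536^{19}<3490$. So Proposition 3(1) gives Theorem 1(1). By Proposition 3(2), it remains to prove Theorem 1(2).

Since $\sum_{l\ge2}|A[l]|\,l^{-19}\le\zeta(18)-1<4\cdot10^{-6}$,
$$|g|\le Mm^{19/2}\text{ on }I\quad\Longrightarrow\quad|g^*-g|\le4\cdot10^{-6}Mm^{19/2}\text{ on }I.\tag{4}$$
By (3) and (4), $e^*(m,\gamma)\ge149.82\,m^{19/2}/\sqrt d$. Hence $\sum_I a(m,\gamma)m^{19/2}\le2k\sqrt d/149.82$. Inserting this into (1) gives the following lemma, in which $u$ is the indicator function of the two types $(1/4d,\pm1)$.

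**Lemma 4.** *Suppose $G\in M^0$ has constant term $\mathfrak e_0$ and satisfies $G^*\ge wu-Km^{19/2}$ on $I$, with $w,K>0$. Then every special form satisfies*
$$1+w\,a_u/k\le K\sqrt d/149.82 .$$

Let $\theta=\sum_{r\in\mathbb Z}q^{r^2/4d}\mathfrak e_r$. Then $\theta^*=u$. The form $\theta E_{10}$ lies in $M^0$, and its coefficients on $I$ are $\theta-R$, where
$$R(m,\gamma)=264\sum_{r\equiv\gamma\ (2d),\ r^2<4dm}\sigma_9(m-r^2/4d).$$
For this form, (1) reads
$$k+a_u=\tfrac12\sum_I a(m,\gamma)R^*(m,\gamma).$$
This is the restriction identity described in the introduction. It computes the weight of the quasi-pullback to $2U\oplus2E_8$ from its divisor.

**Lemma 5.**

1. *We have $0\le R^*\le R$.*
2. *For $m\ge2$, $\ \sum_{r\equiv\gamma,\ r^2<4dm}(m-r^2/4d)^9\le0.7072\,m^{19/2}$. Hence $R\le188\,m^{19/2}$ for $m\ge2$.*
3. *For $m<2$, $R(m,\gamma)=0$ unless $m=1+r^2/4d$ with $r\equiv\gamma$. In that case $R=264$, except that $R(7/4,3)=528$ when $d=3$.*

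*Proof.* (1) Write $\sigma_9(N)=\sum_{i^2\mid N}\psi(N/i^2)$. Then $\psi\ge0$, because its Dirichlet series is $\zeta(s-9)\zeta(s)/\zeta(2s)$. So $R(m,\gamma)$ is the sum of $264\,\psi(N_0)$ over triples $(r,i,N_0)$ with $i,N_0\ge1$, $r\equiv\gamma$ and $m=r^2/4d+i^2N_0$. The subsum with $\gcd(r,i)=1$ is $R^*(m,\gamma)$.

(2) Use $(1-x)^9\le e^{-9x}$ and Poisson summation. The sum divided by $m^{19/2}$ is at most
$$m^{-1/2}\sum_{r\equiv\gamma}e^{-9r^2/4dm}\le\sqrt{\frac{\pi}{9d}}\sum_{h\in\mathbb Z}e^{-\pi^2mh^2/9d}.$$
The right side decreases with $m$. At $m=2$ it equals $2^{-1/2}\sum_{l\in\mathbb Z}e^{-9dl^2/2}<0.7072$. Finally, $\sigma_9(N)\le\zeta(9)N^9$ and $264\cdot0.7072\,\zeta(9)<188$.

(3) The positive integer $m-r^2/4d$ must equal 1, so $r^2<4d$. If $r\neq0$ and both $\pm r$ occur, then $d\mid r$. This forces $d=|r|=3$. ∎

Thus $R^*\le264\,m^{19/2}$ on $I$. Lemma 4 with $G=\theta E_{10}$ gives
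$$1+a_u/k\le264\sqrt d/149.82<1.763\sqrt d.\tag{5}$$
From now on put $K=230\,d^{1/38}$, so that
$$K\sqrt d/149.82<1.5352\,d^{10/19}.$$
If $K\ge264$, that is, if $d\ge189$, then (5) completes the proof of Theorem 1.

## 5. The range $5\le d\le188$

The ratio $R/m^{19/2}$ is largest at the nodal type $(1,0)$. We compensate for this value with two Poincaré series. Put
$$\Delta=264-K,\qquad\xi=\frac{\Delta}{\sqrt d-1.27},\qquad G=\theta E_{10}+\xi\sqrt d\,(P_{1,0}-8P_{2,0}).$$
Both $\xi$ and $\xi\sqrt d$ are positive and decrease with $d$. In our range, $K>239$, $\xi<24.9$ and $\xi\sqrt d<56$. By Lemma 4, it suffices to prove
$$G^*\ge u-Km^{19/2}\quad\text{on }I.\tag{6}$$

### 5.1. The Bessel function

The power series in (B) gives the following values, each with error less than $10^{-6}$.

| $x$ | $j(x)$ | $x$ | $j(x)$ |
|---|---|---|---|
| 1/4 | 0.374250 | 2/3 | 0.055155 |
| 9/20 | 0.157817 | 4/5 | 0.026299 |
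| 1/2 | 0.125393 | 9/10 | 0.013976 |
| 17/32 | 0.108232 | 1 | 0.006640 |
| 4/7 | 0.089192 | 2 | −0.000013 |

We have $j(x)=\prod_i(1-x/x_i)$ with all $x_i>6/5$, because the first positive zero of $J_{19/2}$ is $13.915\ldots$ So $j$ is positive and decreasing on $[0,6/5]$. Also $j(2x)/j(x)^2$ decreases on $[0,3/5]$, since each factor $(1-2x/x_i)/(1-x/x_i)^2$ is positive and decreasing there.

For $z>\nu\ge1/2$ one has $J_\nu(z)^2\le\frac2\pi(z^2-\nu^2)^{-1/2}$ [Wa, §13.74]. This gives $|j(x)|\le B^{-1}x^{-5}(1-0.572/x)^{-1/4}$ for $x\ge1$. In particular,
$$|j|\le0.0032\text{ on }[6/5,\infty),\quad|j|\le0.0019\text{ on }[4/3,\infty),\quad|j|\le0.00023\text{ on }[2,\infty).\tag{7}$$

Put $f(m)=j(m)-8j(2m)$. By (2),
$$G^*=u-R^*+\xi\sqrt d\,(\delta_{1,0}^*-8\delta_{2,0}^*)-B\xi\,m^{19/2}\big(f(m)+\varepsilon(m,\gamma)\big),\tag{8}$$
where $\varepsilon$ collects the terms with $c\ge2$ and the error from (4). In general,
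$$|\varepsilon|\le9\cdot0.001013+9.01\cdot4\cdot10^{-6}<0.0092 .$$
For $m\ge1$ we have $|j(m/4)|\le j(1/4)$ and $|j(m/2)|\le j(1/2)$. Treating $c=2$ separately gives
$$|\varepsilon|\le\frac{j(1/4)+8j(1/2)}{2^{10}}+9(0.001013-2^{-10})+9.01\cdot4\cdot10^{-6}<0.00171\qquad(m\ge1).$$
Moreover $f(1)\le0.006753$, and $f(m)\le j(1)+8\cdot0.00023$ for $m\ge1$. Since $B<150$,
$$B(f+\varepsilon)\le1.27\ \text{ for }m=1,\qquad B(f+\varepsilon)\le1.53\ \text{ for }m\ge1.\tag{9}$$

### 5.2. Proof of (6)

**Case $m<1$.** Here $R^*$ and the $\delta$-terms vanish. It suffices to show $150\,\xi\,(f(m)+0.0092)\le239$.

For $m\le9/20$, put $y=j(m)\ge0.157$. Monotonicity of $j(2x)/j(x)^2$ gives $j(2m)\ge0.56\,y^2$. Hence $f(m)\le y-4.48y^2<0.047$. For larger $m$, monotonicity of $j$ and (7) give:

- $f(m)\le j(9/20)-8j(1)<0.105$ on $[9/20,1/2]$, and $f(1/2)<0.0723$;
- $f(m)\le j(m)$ on $[1/2,3/5]$;
- $f(m)\le j(4/7)+0.0256<0.115$ on $[3/5,1)$;
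- $f(m)\le j(m)+0.0152$ on $[2/3,1)$.

Since $m\equiv\gamma^2/4d\bmod1$, only a few values of $m$ occur for small $d$. The following table finishes this case.

| $d$ | possible $m\in(9/20,1)$ | $f(m)\le$ | $\xi\le$ | $150\,\xi(f+0.0092)\le$ |
|---|---|---|---|---|
| 5 | 4/5 | 0.047 | 24.9 | 210 |
| 6 | 1/2, 2/3 | 0.0723 | 19.42 | 238 |
| 7 | 4/7, 3/4, 25/28 | 0.0892 | 15.94 | 236 |
| 8 | 1/2, 17/32, 25/32 | 0.1083 | 13.52 | 239 |
| $\ge9$ | any | 0.1254 | 11.74 | 238 |

**Case $(m,\gamma)=(1,0)$.** By (8) and (9),
$$G^*(1,0)\ge-264+\xi\sqrt d-1.27\,\xi=-K.$$

**Case $1\le m<2$ and $(m,\gamma)\ne(1,0)$.** The $\delta$-terms vanish. By Lemma 5(3) and Taylor's formula,
$$R^*/m^{19/2}\le264\,(1+1/4d)^{-19/2}\le264-627/d+823/d^2 .$$
By (9), it suffices to show $\Delta+1.53\,\xi\le627/d-823/d^2$. This is the inequality
$$d\Delta\cdot\frac{\sqrt d+0.26}{\sqrt d-1.27}\le627-\frac{823}{d}.\tag{10}$$
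The function $d\Delta=264d-230d^{39/38}$ is concave. It increases up to $d=70.2\ldots$, where its value is less than 476. The fraction on the left of (10) decreases with $d$, and the right side increases. So (10) follows from this table.

| $d$ | $d\Delta\le$ | fraction $\le$ | left side $\le$ | right side $\ge$ |
|---|---|---|---|---|
| 5–8 | 169 | 2.59 | 438 | 462 |
| 9–16 | 266 | 1.89 | 503 | 535 |
| 16–25 | 342 | 1.57 | 537 | 575 |
| 25–36 | 406 | 1.42 | 577 | 594 |
| 36–49 | 451 | 1.33 | 600 | 604 |
| 49–188 | 476 | 1.27 | 605 | 610 |

**Case $m\ge2$.** The functions $\delta^*_{1,0}$ and $\delta^*_{2,0}$ are bounded by 1 in absolute value and have disjoint supports. So the $\delta$-terms in (8) have absolute value at most $8\cdot56<m^{19/2}$. By Lemma 5(2) and (9),
$$G^*\ge-(188+1+1.53\cdot24.9)\,m^{19/2}>-239\,m^{19/2}.$$

This proves (6), and hence Theorem 1 for all $d\ge5$.

## 6. The case $d=3$

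Let a prime denote $q\,d/dq$. The Rankin–Cohen brackets
$$g_1=\theta'E_8-\tfrac1{16}\theta E_8',\qquad g_2=\theta''E_6-\tfrac12\theta'E_6'+\tfrac1{56}\theta E_6''$$
are cusp forms in $M^0$. Put $G=\theta E_{10}+20g_1-48g_2$. Writing $x=r^2/12$, we have
$$G=\sum_{r\in\mathbb Z}\Big(p(x)-\sum_{N\ge1}h_N(x)q^N\Big)q^{x}\mathfrak e_r,$$
where $p(x)=1+20x-48x^2$ and
$$h_N(x)=264\sigma_9(N)-9600\sigma_7(N)\Big(x-\frac N{16}\Big)-24192\sigma_5(N)\Big(x^2-\frac{xN}2+\frac{N^2}{56}\Big).$$
We claim that
$$G^*\ge\tfrac73u-432\,m^{19/2}\quad\text{on }I.\tag{11}$$

The complete list of values with $m<2$ is as follows.

| $m$ | 1/12 | 1/3 | 3/4 | 1 | 13/12 | 4/3 | 7/4 |
|---|---|---|---|---|---|---|---|
| $\gamma$ | ±1 | ±2 | 3 | 0 | ±1 | ±2 | 3 |
| $G^*$ | 7/3 | 0 | −80/3 | −432 | −472 | 1364 | 22608 |

These satisfy (11), since $432(3/4)^{19/2}>28$ and $432(13/12)^{19/2}>900$.

Now let $m\ge2$. The $p$-terms contribute at most two summands to $G^*(m,\gamma)$. Each has the form $\sum_{l\mid s}\mu(l)p(m/l^2)$ with $s^2=12m$, and is at least $-48m^2$. Their total is at least $-0.6\,m^{19/2}$.

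Let $H(m,\gamma)$ be the sum of the $h_N(r^2/12)$ over $r\equiv\gamma$ with $N=m-r^2/12\ge1$. We have
$$h_1(x)=432+2496x-24192x^2<497.$$
For $N\ge2$ the coefficients of $x$ and $x^2$ in $h_N$ are negative. So for $x\ge0$,
$$h_N(x)\le264\zeta(9)N^9+600\zeta(7)N^8<568N^9 .$$
Lemma 5(2) now gives $H\le402\,m^{19/2}$.

Crudely, $|h_N(x)|\le36000\,m^9$, and $H(m,\gamma)$ has at most $2.2\sqrt m$ terms. By (4), $H^*\le402.4\,m^{19/2}$. Thus $G^*\ge-403\,m^{19/2}$ for $m\ge 2$, which proves (11).

Lemma 4 gives $1+\frac73a_u/k\le432\sqrt3/149.82<5$. Therefore
$$1+a_u/k<19/7<2.72<1.5352\cdot3^{10/19}.$$
This completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

Return to a general $\Lambda=2U\oplus\Lambda_0$. We apply Proposition 3 to the type $(1,0)$, whose arrangement $\mathcal H$ is preserved by all of $O^+(\Lambda)$. Put $L=b(1)^{-1/n}$. It suffices to show
$$\sup_F\frac{a(1,0)}k<S^{-1/n}L-1,\tag{12}$$
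where $F$ runs over the special forms for $\Gamma_\Lambda$.

**Lemma 6** (compare [BM]). *On $I$ we have $e^*(m,\gamma)\ge b(m)/\zeta(2)$.*

*Proof.* By [BK], $e(m,\gamma)=b(m)\prod_p\rho_p(m,\gamma)$, with local densities
$$\rho_p(m,\gamma)=\lim_{\nu\to\infty}p^\nu\operatorname{vol}\{v\in\gamma+\Lambda_p:Q(v)\equiv m\bmod p^\nu\},\qquad\operatorname{vol}(\Lambda_p)=1.$$
Substituting $v=pv'$ shows that the vectors in $p\Lambda_p^\vee$ contribute $p^{-n}\sum_{p\gamma'=\gamma}\rho_p(m/p^2,\gamma')$. Scaling by $p$ leaves the densities at other primes unchanged, and $b(m/p^2)=p^{-n}b(m)$. Hence $e^*=b\prod_p\rho_p^*$, where $\rho^*_p$ is the density of the vectors outside $p\Lambda^\vee_p$.

Count only the vectors whose $2U$-component is nonzero modulo $p$. Every congruence $x_1x_2+x_3x_4\equiv z\bmod p$ has at least $p^3-p$ nonzero solutions, all nonsingular. By Hensel's lemma, $\rho_p^*\ge1-p^{-2}$. ∎

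Let $F$ be special and put $\alpha=\hat a/2k$. By (3), Lemma 6 and $|A[l]|\le l^{n-2}$,
$$\sum_I|\alpha(m,\gamma)|\,b(m)\le\Big(\sum_l|A[l]|\,l^{-n}\Big)\frac1{2k}\sum_Ia(m,\gamma)\,b(m)\le\zeta(2)^2<3.\tag{13}$$
Applying (1) to a Poincaré series gives, for all $(m_0,\gamma_0)\in I$,
$$|\alpha(m_0,\gamma_0)|\le\sum_I|\alpha(m,\gamma)|\,b(m)\sum_cs_c\,|j(mm_0/c^2)|\le3S.\tag{14}$$
Also $a(1,0)/2k=\sum_{l\ge1}\alpha(l^2,0)$ and $b(l^2)=(l/L)^n$. So (13) gives
$$\sum_{l\ge y}|\alpha(l^2,0)|\le3(L/y)^n\qquad(y>0).\tag{15}$$

### Part (1)

Take $y=L^{n/(n+1)}$. Use (14) for $l<y$ and (15) for $l\ge y$. This gives
$$a(1,0)/k\le6(S+1)L^{n/(n+1)}.$$
Since $s_c\le\min\{c^{-1},|A|^{1/2}c^{-3/2}\}$, we have $S\le3+\log|A|$. For fixed $n$, the number $L$ is a constant multiple of $|A|^{1/2n}$. Hence (12) holds once $|A|$ is large. There are only finitely many lattices of given rank and bounded determinant, so part (1) follows.

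### Part (2)

If $\Lambda_1$ is an even overlattice of $\Lambda$, then $\Gamma_\Lambda\subset\Gamma_{\Lambda_1}$, and the rational hyperplanes are the same. So we may assume that $\Lambda$ is maximal. We also assume $n\ge10$.

A primitive isotropic vector in a maximal even lattice splits off a copy of $U$. By Meyer's theorem, applied twice, $\Lambda$ therefore splits $2U$. Each $\Lambda_p$ is a sum of hyperbolic planes and an anisotropic lattice of rank at most four. Hence $|A[c]|\le c^4$, and
$$S\le\sum_cc\,s_c\le\zeta(n/2-3)<2 .$$
All estimates below are uniform in $\Lambda$ and $F$ as $n\to\infty$.

Poisson's integral reads
$$j(z)=C\int_{-1}^1(1-s^2)^{\kappa-3/2}\cos(4\pi s\sqrt z)\,ds,\qquad C=\frac{\Gamma(\kappa)}{\sqrt\pi\,\Gamma(\kappa-1/2)}\le\sqrt\kappa.$$
One integration by parts gives $|j(z)|\le\sqrt{\kappa/z}$.

Put $\beta=(2\pi)^\kappa/\Gamma(\kappa)$ and $x=\frac14(\beta|A|^{1/2})^{-2/n}$. Stirling's formula gives $\beta^{-2/n}\asymp n$. Hence
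$$x=O(n),\qquad L\ge\beta^{-1/n}\to\infty,\qquad L\sqrt x=\tfrac12\beta^{-2/n}\asymp n .$$

At most $|A|(x+1)$ elements of $I$ have $m\le x$. By (14), each satisfies $|\alpha(m,\gamma)|\,b(m)\le6\cdot2^{-n}/|A|$. Split the first sum in (14) at $m=x$, and use (13) for the part with $m>x$. We obtain
$$|\alpha(l^2,0)|\le12(x+1)2^{-n}+\frac{6\sqrt\kappa}{l\sqrt x}.$$
This is $O(n^{-1/4})$ for $l\ge n^{-1/4}L$.

Use this bound for $n^{-1/4}L\le l<L$. Use (14) for smaller $l$, and (15) for $l\ge L$. Then
$$a(1,0)/2k\le O(n^{-1/4})\,L+3=o(L).$$
Since $S<2$, inequality (12) holds for all large $n$. This proves Theorem 2. ∎

## 8. The three remaining degrees

For $d=1,2,4$ there are special forms of weights $75$, $54$ and $40$, each with $k+a_u=132$; see the relations in [Pe, Table 1]. Their ratios $1+a_u/k$ are $1.76$, $2.44\ldots$ and $3.3$. Each exceeds $1.536\,d^{10/19}$.

So Theorem 1(2) is false in exactly these three degrees, and sharper estimates for special forms would not remove the exceptions. Whether the two cones agree for $\mathcal F_2$, $\mathcal F_4$ and $\mathcal F_8$ remains open.
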